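\documentclass[english]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mor}{Mor}
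\DeclareMathOperator{\rk}{rk}

\title[Rational simple connectedness and rational points]{Rational simple connectedness and rational points over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $(X,L)$ be a smooth polarised variety over the function field of a complex surface. Suppose that, geometrically, the lines through a general point form a rationally connected variety, and that the space of long chains of free lines between two general points is rationally connected by complete curves. It is proved that $X$ has a rational point. In contrast with the theorem of de Jong, He and Starr, no very twisting surface is assumed and no condition is imposed on the degenerate fibres. The main step constructs twisting surfaces from the rational connectedness of the spaces of chains.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

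A rationally connected fibration over a complex curve has a section \cite{GHS}. Rational simple connectedness was introduced to play the same role over a surface. The principle of de Jong and Starr, called (P) in \cite{dJHS}, predicts that if the fibres have rationally connected path spaces, then a Brauer class is the only obstruction to a rational section. This prediction motivates the study of individual varieties, such as the work of Fanelli, Gruson and Perrin on the threefold $V_5$ \cite{FGP}.

The closest earlier result is the theorem of de Jong, He and Starr \cite{dJHS}, which completed the proof of Serre's Conjecture~II for function fields. Their paths are chains of free lines, and they need two further hypotheses. The fibres must be irreducible, and the polarisation ample, over the complement of finitely many points of the surface. More seriously, the general fibre must contain a \emph{very twisting surface}. These surfaces were introduced in \cite{HS} and have been constructed case by case: on hypersurfaces and complete intersections \cite{St, De}, on Grassmannians \cite{dJS} and on other homogeneous spaces \cite{dJHS}.

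We prove the principle from a hypothesis on the path spaces alone. Call a polarised variety \emph{rationally simply connected by chains} if the lines through a general point, and the sufficiently long chains of free lines between two general points, form rationally connected varieties (cf.~Definition~\ref{Def:RSC}).

\begin{maintheorem}
{\rm (= Theorem~\ref{Thm:Main})}
Let $K$ be the function field of a complex surface, $X$ a smooth projective $K$-variety and $L$ an ample line bundle on $X$. If $(X,L)$ is geometrically rationally simply connected by chains, then $X(K)\neq\emptyset$.
\end{maintheorem}

Requiring $L$ to be defined over $K$ is the vanishing of the Brauer class, and Severi--Brauer varieties show that it cannot be omitted. The main new ingredient is the following.

\begin{maintheorem}
{\rm (= Theorem~\ref{Thm:Twist})}
A variety which is rationally simply connected by chains carries a twisting family of rational surfaces.
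\end{maintheorem}

The rulings of these surfaces are smoothings of very long chains, rather than lines. To construct them, we superpose all the translates along a long chain of a few rational curves in the space of short chains. A convexity argument then excludes quotients of non-positive degree of the relevant bundle of deformations.

One difference with \cite{dJHS} should be stressed. The space of chains of free lines need not be proper. We ask that it be rationally connected by complete curves, whereas \cite{dJHS} only ask that it be birational to a rationally connected variety. The two conditions agree when all lines are free; Corollary~\ref{Cor:Cases} gives another criterion. We do not know whether the birational condition alone suffices. Nor do we treat the definitions by Kontsevich spaces used in \cite{FGP}. In particular $V_5$, which has three lines through a general point, is not covered.

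Section~\ref{Sec:Chains} contains the definitions and the construction of suitable curves in spaces of chains. Twisting surfaces are produced in Section~\ref{Sec:Twist}. Section~\ref{Sec:Sections} studies sections over a curve. It follows the strategy of \cite{dJHS}, with special local models at the degenerate fibres, and uses the recent proof of weak approximation at all places in the preprint \cite{Wu}. The main theorem is deduced in Section~\ref{Sec:Points}, which ends with examples and questions.

\section{Rational simple connectedness by chains of lines}\label{Sec:Chains}

Let $X$ be a smooth complex projective variety of positive dimension and $L$ an ample line bundle. All algebraically closed fields in this paper are isomorphic to $\C$, and we apply results over $\C$ to them without comment.

A \emph{line} is a morphism $\P^1\to X$ of $L$-degree one, up to reparametrisation. A \emph{link} is a free line with two marked points, which may coincide. Links form a smooth scheme, and both evaluation maps to $X$ are smooth. Let $\Ch_n$ be the space of \emph{chains} of $n$ links, each starting where the previous one ends. We write $x_0,\dots,x_n\in X$ for the vertices, $L_i=x_i^*L$ and
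$$\ev=(x_0,x_n)\colon \Ch_n\to X\times X.$$
Passing to a subchain is a smooth morphism.

\begin{definition}\label{Def:RSC}
We say that $(X,L)$ is \emph{birationally rationally simply connected by chains} if:
\begin{enumerate}
\item the lines through a general point of $X$ form a (non-empty, irreducible) rationally connected variety;
\item for some $\ell\ge2$, the map $\ev$ is dominant on $\Ch_{\ell-1}$, and its general fibre on $\Ch_\ell$ is irreducible and birational to a rationally connected projective variety.
\end{enumerate}
If moreover the general fibre in (2) contains a very free curve $\P^1\to\ev^{-1}(x,y)$, then $(X,L)$ is {\bf rationally simply connected by chains}.
\end{definition}

The birational notion is the one used in \cite{dJHS}. By (1), every $\Ch_n$ is irreducible. For $n\ge\ell$, factor $\ev$ through $\Ch_{n-\ell}\times X$. Then \cite[Corollary~1.3]{GHS} shows that its general fibre is irreducible and birationally rationally connected.

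The \emph{ample part} of a globally generated bundle $G$ on $\P^1$ is the sum of its summands of positive degree. We will often use the following observation.
\begin{itemize}
\item[$(*)$] If a line bundle $N$ has a non-zero map to $G^\vee$, then $\deg N\le0$. In case of equality, the image annihilates the ample part of $G$.
\end{itemize}

\begin{notation}
A \emph{framing} of a chain is the choice of a non-zero vector of $L$ at each vertex. Framed chains form a torsor over $\Ch_n$ under $\G_m^{n+1}$. Its tangent bundle descends to a bundle $\T$ on $\Ch_n$, with an exact sequence
$$0\to\textstyle\bigoplus_i\O e_i\to\T\to T_{\Ch_n}\to0.$$
A vector of $\T$ is \emph{supported in} $(u,v)$ if it fixes the framed subchain ending at $x_u$ and the framed subchain starting at $x_v$.

A \emph{move} of length $m$ is a rational curve $R\colon\P^1\to\Ch_m$ contracted by $\ev$, along which $\ev$ is smooth with globally generated relative tangent bundle. Its \emph{profile} is the non-negative function $h(i)=\deg R^*L_i$, extended by zero. Deformations of $R$ pass through a general chain. Given a general chain indexed by a long interval of integers, the \emph{translate} $R_j$ is obtained by moving the part between $x_j$ and $x_{j+m}$ along such a deformation. The restriction of $\T$ to $R_j$ is an extension of a trivial bundle by the bundle of vectors supported in $(j,j+m)$. Both are globally generated, hence so is $\T|_{R_j}$.
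\end{notation}

\begin{lemma}\label{Lem:Moves}
Let $(X,L)$ be rationally simply connected by chains. There are two moves, of lengths $\ell$ and $2\ell$, with the following properties.
\begin{enumerate}
\item The indicator function $\delta_i$ of $\{i\}$ is an integral combination of the profiles of their translates inside $[i-\ell,i+\ell]$, with coefficients independent of $i$.
\item Let $v-u\ge\ell$. At a general chain, every vector of $\T$ supported in $(u,v)$ lies in the span of the ample parts of $\T$ on their translates inside $[u-\ell,v+\ell]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first move $R$ is the very free curve of Definition~\ref{Def:RSC}; let $h$ be its profile.

For the second, take a general chain of length $2\ell-1$ and insert a vertex which slides along the middle line. This gives a curve $\beta$ of profile $\delta_\ell$ in a fibre $\Phi$ of $\ev$ on $\Ch_{2\ell}$. The map $(x_0,x_\ell,x_{2\ell})$ is smooth along $\beta$, because $\ev$ is smooth at the two outer subchains of length $\ell-1$. Through a general point of $\beta$ passes the curve $(R,R)$, which is very free in a fibre of $x_\ell\colon\Phi\to X$. Attach many such teeth. By \cite[II.7.9 and II.7.10.1]{K}, a subcomb with many teeth smooths in $\Phi$ to a curve on which $T_{\Phi/X}$ is globally generated. Its image in $X$ is a free line, so it is a move. Its profile is $\delta_\ell+k\,(h+h(\cdot-\ell))$ for some $k$. This proves (1).

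For (2), first ignore the framings. If $v-u>\ell$, we may subtract from the given vector one which is supported in $(u,u+\ell)$ and agrees with it on the first link, since $\ev$ is generically smooth on $\Ch_{\ell-1}$. By induction, the vector is a sum of vectors supported in intervals $(j,j+\ell)\subset(u,v)$. As $R$ is very free, each of these lifts to the ample part of $\T|_{R_j}$.

It remains to obtain the $e_i$ with $u<i<v$. On a move of profile $h'$, a homomorphism $\T\to\O$ sending $e_i$ to $c_i$ splits the Atiyah class of $\sum c_iL_i$, so $\sum c_ih'(i)=0$. Thus $\sum h'(i)e_i$ lies in the ample part, and we conclude by (1).
\end{proof}

\section{Twisting surfaces}\label{Sec:Twist}

Let $M_n\subset\Mor(\P^1,X)$ be the irreducible component containing the smoothings of chains of $n$ free lines. Let $M_{n,x}$ be the locus where $0$ maps to $x$. For general $x$ it is irreducible: the chains starting at $x$ form an irreducible family of unobstructed stable maps, which singles out one of its components.

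\begin{definition}\label{Def:Twist}
A \emph{twisting family} of degree $n$ is an irreducible family of rational maps $f\colon\P^1\times\P^1\dashrightarrow X$, regular along $\P^1\times\{0\}$ and with general ruling $f(t,\cdot)$ in $M_n$, such that:
\begin{itemize}
\item the curves $\Gamma=f(\cdot,0)$ dominate a component of the space of non-constant free morphisms $\P^1\to X$;
\item for a general $\Gamma$, the pairs $(f(0,\cdot),f(\infty,\cdot))$ dominate $M_{n,\Gamma(0)}\times M_{n,\Gamma(\infty)}$.
\end{itemize}
\end{definition}

\begin{theorem}\label{Thm:Twist}
If $(X,L)$ is rationally simply connected by chains, then it has a twisting family of degree $n$ for every sufficiently large $n$.
\end{theorem}

\subsection{Smoothing chains}

View a link as a two-pointed stable map. When its marked points coincide, they lie on a contracted component, to which the line is attached as a \emph{bubble}. Gluing embeds $\Ch_n$ in $\overline M_{0,2}(X,n)$ as a locus of unobstructed maps without automorphisms.

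Let $W$ be a small smooth Zariski open neighbourhood of $\Ch_n$. Its members are chains of rational curves from $p_0$ to $p_\infty$, with some lines attached as bubbles. For $0<i<n$, let $\Delta_i$ be the divisor where a node separates $p_0$ from $p_\infty$ and leaves degree $i$ on the side of $p_0$. These divisors meet transversally along $\Ch_n$. Put $\Delta=\sum\Delta_i$, and let $\psi_0,\psi_\infty$ be the cotangent lines at the marked points.

The tangent line at the first point of the $i$-th link is $L_{i-1}\otimes L_i^{-1}$. Hence, on $\Ch_n$,
\begin{equation}\label{Eq:Classes}
\psi_0=L_1-L_0,\qquad \psi_\infty=L_{n-1}-L_n,\qquad \Delta_i=2L_i-L_{i-1}-L_{i+1}.
\end{equation}

Contracting the bubbles gives a smooth morphism from $W$ to the stack of two-pointed chains of rational curves. Its fibres are spaces of \emph{parametrised} stable maps. Its relative tangent bundle $E$ has the following descriptions:
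\begin{itemize}
\item at a map $f\colon C\to X$ without bubbles, $E=H^0(C,f^*T_X)$;
\item along $\Delta_i$, it is the fibre product over $T_X$ of the analogous bundles for the two halves of the curve;
\item along $\Ch_n$, it is $\T/\O(e_0+\dots+e_n)$, because a framing up to a common scalar is the same as a parametrisation of every link.
\end{itemize}
Let $V_0,V_\infty\subset E$ be the kernels of evaluation at $p_0$ and at $p_\infty$. Along $\Ch_n$ they are the subbundles of $\T$ which fix the first, respectively the last, framed vertex.

\begin{lemma}\label{Lem:ab}
There are homomorphisms $a\colon V_0\otimes\psi_0^{-1}\to V_\infty$ and $b\colon V_\infty\otimes\psi_\infty^{-1}\to V_0$ whose composites are multiplication by an equation of $\Delta$. At a map without bubbles, the image of $b$ consists of sections vanishing on all components but the last, and symmetrically for $a$.
\end{lemma}

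\begin{proof}
Let $\pi$ be the universal curve. Away from the bubbles, we multiply sections by the line bundles $\pi_*\O(p_0-p_\infty)=\psi_0^{-1}$ and $\pi_*\O(p_\infty-p_0)=\psi_\infty^{-1}$. The assertions are clear there. It suffices to extend the maps across the general point of the divisor of curves with one bubble.

Near such a point, parametrise the main component by a coordinate $w$ with $p_0=0$ and $p_\infty=\infty$. The universal curve is the blow-up of a trivial $\P^1$-bundle along a smooth centre contained in $\{w=w_0\}$, for a unit $w_0$ on the base. Let $D$ be the exceptional divisor. Vector fields acquire at most a simple pole along $D$ on the blow-up, so
$$\pi_*f^*T_X\subset E\subset\pi_*(f^*T_X(D)).$$
The function $w-w_0$ vanishes on $D$. So for a section $s$ of $V_\infty$ we have $(w-w_0)s\in\pi_*f^*T_X$, whence $ws\in V_0$. The same argument applies to $w^{-1}$.
\end{proof}

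\subsection{Test curves and leading terms}

Put $c=2\ell$. From now on $C$ denotes a constant, varying from line to line, which depends only on $X$ and on the two moves of Lemma~\ref{Lem:Moves}.

For either move $R$ and $-c<j<n$, the \emph{test curve} $R_j$ is a general translate, truncated to the vertices $0,\dots,n$. It is a free or constant curve in $\Ch_n$. The discussion in Section~\ref{Sec:Chains} gives:
\begin{itemize}
\item[(T1)] If $j\ge0$, then $V_0|_{R_j}$ is globally generated, with the same ample part as $\T|_{R_j}$. The same holds for $V_\infty$ if $j\le n-c$.
\item[(T2)] On every test curve, the negative summands of $V_0$ and of $V_\infty$ have total degree at least $-C$.
\item[(T3)] The bundle $\T$ is globally generated on every test curve. The ample parts have rank at most $C$ and span $\T$ at a general point. The same holds for the bundle $\T$ of any subchain.
\end{itemize}
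For (T2), note that these bundles are extensions of a trivial bundle by one of finitely many bundles independent of $n$. For (T3), extend a vector to a finitely supported vector on a longer chain and apply Lemma~\ref{Lem:Moves}(2).

Summing over both moves and over all $-c<j<n$, set
$$\alpha=\sum R_j,\qquad \alpha^+=\sum(j+c)R_j,\qquad \alpha^-=\sum(n-j)R_j.$$
Then $\alpha^++\alpha^-=(n+c)\alpha$. The number $\alpha\cdot L_i$ is positive and independent of $i$, and $\alpha^\pm\cdot L_i$ is an affine function of $i$ of bounded slope. By \eqref{Eq:Classes},
\begin{equation}\label{Eq:Alpha}
\begin{gathered}
\alpha\cdot\Delta_i=\alpha^\pm\cdot\Delta_i=0,\qquad\alpha\cdot\psi_0=\alpha\cdot\psi_\infty=0,\\
|\alpha^\pm\cdot\psi_0|\le C,\qquad|\alpha^\pm\cdot\psi_\infty|\le C.
\end{gathered}
\end{equation}

Let $\lambda_1,\dots,\lambda_{n-1}$ be positive real weights, linearly independent over $\mathbb Q$. They filter $\O_W$ by monomial ideals in the equations of the $\Delta_i$. The graded pieces are the line bundles $\O_{\Ch_n}(-s\Delta)$, where $s\in\mathbb N^{n-1}$ and $s\Delta=\sum s_i\Delta_i$. So a non-zero map from a line bundle $\Lambda$ to a vector bundle $G$ has an \emph{exponent} $s$ and a non-zero \emph{leading term}
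$$(\Lambda+s\Delta)|_{\Ch_n}\to G|_{\Ch_n}.$$
The same applies on an intersection of some of the $\Delta_i$. By \eqref{Eq:Alpha}, passing to the leading term does not change degrees on $\alpha$ or $\alpha^\pm$.

\begin{proposition}\label{Prop:Key}
For large $n$, every non-zero subsheaf $\xi\subset V_0^\vee$ on $W$ satisfies $\alpha\cdot\det\xi<0$.
\end{proposition}

\begin{proof}
Suppose not. We may take $\xi$ saturated, of rank $r$. Put $\Lambda=\det\xi$ and let $p\colon\Lambda\to\bigwedge^rV_0^\vee$ be the Pl\"ucker map. By Lemma~\ref{Lem:ab}, $\xi$ corresponds to a saturated subsheaf $\xi'\subset V_\infty^\vee$. Its determinant $\Lambda'$ equals $\Lambda-r\psi_\infty$ modulo the $\Delta_i$. Thus $\alpha\cdot\Lambda'=\alpha\cdot\Lambda\ge0$, and each step below has a mirror image for $\xi'$.

\smallskip
\emph{Step 1: degrees on test curves.} Fix any weights, let $s$ be the exponent of $p$, and put $N=\Lambda+s\Delta$. By (T1) and (T2), we have $R_j\cdot N\le C$ always, and $R_j\cdot N\le0$ for $j\ge0$. The sum of these numbers is $\alpha\cdot\Lambda\ge0$. Hence all of them are bounded, and at most $C$ of them are non-zero.

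If $j\ge0$ and $R_j\cdot N=0$, then by $(*)$ the contraction of the leading term of $p$ with the ample part of $V_0|_{R_j}$ vanishes. By (T3), these ample parts span a subspace of $V_0$ of codimension at most $C$. Therefore $r\le C$.

The test curves with $j<0$ have weight at most $c$ in $\alpha^+$, so $\alpha^+\cdot\Lambda\le C$. Symmetrically, $\alpha^-\cdot\Lambda'\le C$. As $r\le C$, this gives $\alpha^-\cdot\Lambda\le C$, and hence
\begin{equation}\label{Eq:Lower}
\alpha^+\cdot\Lambda=(n+c)\,\alpha\cdot\Lambda-\alpha^-\cdot\Lambda\ge-C.
\end{equation}
A test curve with $R_j\cdot N<0$ contributes at most $-(j+c)$ to $\alpha^+\cdot\Lambda$. So
\begin{equation}\label{Eq:Zero}
R_j\cdot N=0\quad\text{for all }j\ge C.
\end{equation}

\emph{Step 2: $s_i\le C$ for all $i$, and $s_i=0$ for $i\ge C$.} Let $s^*$ be the exponent of $p$ for other weights, and put $d=s-s^*$, extended by zero. By Step~1, the divisor
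$$d\Delta=\sum_{i=0}^n(2d_i-d_{i-1}-d_{i+1})L_i$$
has bounded degree on all test curves, and degree zero when $j\ge C$. By Lemma~\ref{Lem:Moves}(1), its coefficients are bounded, and they vanish for $C\le i\le n$. Descending from $d_{n+1}=d_n=0$, we find that $d_i=0$ for $i\ge C$, and then that $|d_i|\le C$ for all $i$.

Since $\xi$ is saturated, $p$ does not vanish along $\Delta_i$. So $s^*_i=0$ when the $i$-th weight is large enough. Taking each $i$ in turn proves the claim.

\smallskip
\emph{Step 3: a vanishing statement.} Let $J$ be the set of integers in $[n/8,7n/8]$, and let $Z$ be the component of $\bigcap_{i\in J}\Delta_i$ containing $\Ch_n$. A general point of $Z$ is a general chain of lines with one more smooth rational curve at each end. View $p$ as a map $\Lambda\to\bigwedge^{r-1}V_0^\vee\otimes V_0^\vee$, and apply the transpose of $b$ to the second factor. We get a non-zero map
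$$q\colon\Lambda\to\textstyle\bigwedge^{r-1}V_0^\vee\otimes V_\infty^\vee\otimes\psi_\infty.$$
We claim that $q$ vanishes on $Z$.

Put $u=\lfloor n/4\rfloor$ and $v=\lfloor3n/4\rfloor$. By Step~2, $p|_Z\neq0$. The test curves inside $J$ deform to curves through a general point of $Z$, by moving only the middle lines. By \eqref{Eq:Zero} and Step~2, $\Lambda$ has degree zero on them. By $(*)$ and Lemma~\ref{Lem:Moves}(2), the contraction of $p|_Z$ with any vector supported in $(u,v)$ therefore vanishes.

Let $F\subset V_0|_Z$ consist of the vectors which vanish on the part of the curve ending at $x_u$. Let $G$ be the bundle of first order deformations of the parametrised part starting at $x_v$, together with a frame at $x_v$. Thus $G|_{\Ch_n}$ is the bundle $\T$ of the subchain $[v,n]$. Parametrised links transport a fixed frame at $x_u$ to $x_v$. This gives a map $F\to G$, whose kernel consists of the vectors supported in $(u,v)$.

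The map $F\to G$ is surjective wherever $\ev$ is smooth at some subchain between $x_u$ and $x_v$. This holds along every test curve, since a test curve leaves some general subchain of length $\ell$ unchanged. On this open subset of $Z$, contraction with $F$ defines a map
$$\textstyle\Lambda\to\bigwedge^{r-1}V_0^\vee\otimes G^\vee.$$
Suppose it is non-zero, and let $N_1$ be the source of its leading term. As in Step~1, $R_j\cdot N_1\le C$ always, and $R_j\cdot N_1\le0$ for $j\ge0$. By (T3) and $(*)$, we have $R_j\cdot N_1<0$ for some $j>v-c$. Then $\alpha^+\cdot\Lambda\le C-v$, contradicting \eqref{Eq:Lower}.

So the contraction of $p|_Z$ with $F$ vanishes. At a general point of $Z$, the image of $b$ lies in $F$. The claim follows.

\smallskip
\emph{Step 4: convexity.} Choose the weights in $[1,11/10]$, and write the exponent of $q$ as $s+t$. By Step~2, $t_i\ge-C$ for all $i$ and $t_i\ge0$ for $i\ge C$. Define $t'$ in the same way from $\xi'$ and $a$.

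Let $\nu$ be the monomial valuation with these weights. Choose a basis $\eta_1,\dots,\eta_r$ of the generic fibre of $\xi$ which is part of a basis of $V_0^\vee$ over the valuation ring. Expanding $q$ in this basis gives $\sum\lambda_it_i=\min_k\nu(b^\vee\eta_k)$. Similarly, $a^\vee$ raises the valuation of every vector of $\xi'$ by at least $\sum\lambda_it'_i$. Both sums are non-negative. Since $a^\vee b^\vee$ is an equation of $\Delta$,
\begin{equation}\label{Eq:Sum}
\sum\lambda_it_i+\sum\lambda_it'_i\le\sum\lambda_i\le 11n/10.
\end{equation}

Let $h$ be the profile of either move $R$, and put $g(j)=\sum_ih(i-j)t_i$. For $C\le j\le n-C$, the dual of the target of $q$ is globally generated on $R_j$. So $R_j\cdot(N+t\Delta)\le0$. By \eqref{Eq:Zero} and \eqref{Eq:Classes}, this says that
$$2g(j)-g(j-1)-g(j+1)\le0.$$
In this range, $g$ is thus a convex sequence of non-negative integers. Its sum is at most $Cn$, by \eqref{Eq:Sum}. If $g(j)\ne g(j+1)$, then $g$ increases by at least one at every step in one of the two directions. This forces $j$ to be within $C\sqrt n$ of an end of the range. Hence $g$ is constant on the rest of the range.

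By Lemma~\ref{Lem:Moves}(1), $t$ is constant on $J$. By Step~3, it is not zero there. So $\sum\lambda_it_i\ge3n/4-C$, and likewise for $t'$. For large $n$ this contradicts \eqref{Eq:Sum}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Twist}]
Glue the test curves at a general point of $\Ch_n$ and smooth. This gives a free rational curve of class $\alpha$ in $\Ch_n$. It is free in $W$, since $\alpha\cdot\Delta_i=0$.

Among its deformations through a general point of $W$, choose the same number from each irreducible component, and attach them to a contracted handle. Through each general point, these combs form an irreducible family of unobstructed maps. Their smoothings therefore form a family of free curves whose evaluation map to $W$ has irreducible general fibres. Its class is $k\alpha$, and we may take $k>(\rk V_0)^2$. Let $R$ be a general member.

We apply the Grauert--M\"ulich argument (cf.~\cite[II.2.1]{OSS}, and \cite{PRT} for free curves). Suppose that $V_0^\vee|_R$ has a summand of non-negative degree. Order the summands by decreasing degree. Let $S$ be the sum of those before the first gap of size at least two, or of all of them if there is no such gap. Then $\deg S\ge-(\rk V_0)^2$.

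On $R$, the relative tangent bundle of the evaluation map has summands of degree at least $-1$, while $\mathcal Hom(S,V_0^\vee/S)$ has summands of degree at most $-2$. So $S$ is constant along the fibres of the evaluation map, and descends to a saturated subsheaf $\xi\subset V_0^\vee$. Now $k\alpha\cdot\det\xi=\deg S>-k$, so $\alpha\cdot\det\xi\ge0$. This contradicts Proposition~\ref{Prop:Key}. Hence $V_0|_R$ is ample.

The curve $R$ is disjoint from $\Delta$, and $\psi_0$ is trivial on it. So $R$ lifts to the space of maps parametrised by $\P^1$, and gives a rational map $f\colon\P^1\times\P^1\dashrightarrow X$ regular along $\P^1\times\{0\}$. The curve $\Gamma=f(\cdot,0)$ is free, of degree $k\alpha\cdot L_0>0$. The relative tangent bundle of evaluation at $0$ is $V_0$, and $H^1(R,V_0(-2))=0$. So the deformations of $f$ form a twisting family.
\end{proof}

\section{Sections over a curve}\label{Sec:Sections}

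Let $k$ be the function field of a complex curve. Let $B$ be a smooth projective geometrically connected curve of genus $g$ over $k$, and put $K=k(B)$. Let $(X,L)$ be a polarised $K$-variety which extends to a smooth projective polarised family over the complement of a finite set $\Sigma\subset B$.

\begin{theorem}\label{Thm:Curve}
Suppose that $(X,L)$ is geometrically birationally rationally simply connected by chains, and that geometrically it has a twisting family. Suppose also that $X$ has a pointed free line over the completion $K_b$ for every $b\in\Sigma$. Then $X(K)\ne\emptyset$.
\end{theorem}

We use two external results.
\begin{itemize}
\item \emph{Weak approximation.} If $Y$ is smooth, projective and rationally connected over the function field $F$ of a complex curve, then $Y(F)$ is dense in $\prod_bY(F_b)$. This follows from \cite[Theorem~1]{Wu}, applied to a complex curve viewed over $\mathbb R$. That paper also reports work of Liu, and of Starr and Tian, on this statement.
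\item \emph{Special fibres.} Let $Y\to P$ be a dominant morphism of smooth projective $k$-varieties with rationally connected general fibre. The fibre over any $k$-point contains a geometrically irreducible rationally connected subvariety \cite{HX}. So it has a $k$-point, by \cite{GHS}.
\end{itemize}

\subsection{Models at the degenerate fibres}

Fix $b\in\Sigma$, with completed local ring $O=\kappa[[z]]$, and put $\bar O=\bar\kappa[[z]]$. By a \emph{model} we mean a smooth $O$-scheme obtained from a projective model by blowing up and deleting closed subsets of the special fibre.

Given a model $\X$, a link over $\bar\kappa((z))$ is \emph{small} if it has a coordinate in which both marked points lie in $\bar O$ and the line extends to a morphism $\A^1_{\bar O}\to\X$. This condition is open in the $z$-adic topology.

\begin{lemma}\label{Lem:Model}
There is a model $\X$ with $\X(O)\neq\emptyset$ such that any two points of $\X(\bar O)$ are joined by a chain of small links.
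\end{lemma}

\begin{proof}
The tangent directions of the lines span a distribution on $X$. A general chain of lines lies in one leaf of the foliation which this distribution generates. Since chains join general points, that foliation is $T_X$.

The $K_b$-points of a smooth irreducible variety are Zariski dense as soon as there is one. So we may choose a general $x\in X(K_b)$ and finitely many free $K_b$-lines through $x$ whose directions span the distribution at $x$. Put each of them in a family $S$ of parametrised free lines such that $S\times\A^1\to X$ is \'etale at the point over $x$. Translation in $\A^1$ then defines a vector field $\theta$ on a $z$-adic neighbourhood of $x$. Fix iterated brackets $\theta_1,\dots,\theta_{\dim X}$ of these fields which form a basis at $x$.

Start from a regular projective model and repeatedly blow up the reduction of $x$. We get a model whose formal completion is an arbitrarily small polydisc around $x$. Multiply the fields $\theta$ by a power of $z$, so that they are integral and divisible by $z$. The flows $\exp(t\theta)$ are then actions of the $z$-adic completion of $\G_{a,O}$ on that of the model. Their orbits are discs on free lines, so they join points by small links.

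Let $Y$ be the orbit of the reduction of $x$ under the group generated by these flows. As an orbit of a group generated by algebraic $\G_a$-actions, $Y$ is locally closed, smooth and geometrically irreducible. If it is not open in the special fibre, delete $\overline Y\setminus Y$ and take the dilatation along $Y$. The flows lift, by the universal property of the dilatation, so the brackets remain integral. The valuation of $\theta_1\wedge\dots\wedge\theta_{\dim X}$ at $x$ drops by the codimension of $Y$ in the fibre. After finitely many such steps $Y$ is therefore open, and we delete the rest of the special fibre.

The group generated by the flows is now transitive on residue discs. For any $x'\in\X(\bar O)$, a suitable composite of flows applied to $x'$ dominates the special fibre, so it is smooth somewhere. By Hensel's lemma, the orbit of $x'$ contains a residue disc. Hence it is all of $\X(\bar O)$.
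\end{proof}

Let $\X\to B$ be the smooth quasi-projective family given by these models over $\Sigma$ and by the projective family elsewhere. Extend $L$ to $\X$. We work over $\bar k$ until the last paragraph of this section.

\subsection{Porcupines}

This subsection adapts the corresponding arguments of \cite{dJHS} to $\X$.

A section $\sigma$ is \emph{free} if $H^1(\sigma^*T_{\X/B}(-b))=0$ for all $b\in B$. Let $\X^\circ$ be a dense open set, lying over $B\setminus\Sigma$, at whose points all lines are free and form a smooth rationally connected variety. A \emph{porcupine} is a free section, its \emph{body}, with lines attached at points of $\X^\circ$ in distinct fibres. It is an unobstructed stable map without automorphisms.

Fix $2g+1$ very general fibres of $\X$. A section, or a pair of sections, is \emph{generic} if its values in these fibres are very general. Generic sections exist by weak approximation. They are free. Indeed, generic smoothness shows that $H^0(\sigma^*T_{\X/B})$ surjects onto the tangent spaces at these $2g+1$ points, so every quotient line bundle of $\sigma^*T_{\X/B}$ has degree at least $2g$.

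\begin{lemma}\label{Lem:Stable}
Let $(\sigma,\sigma')$ be a generic pair. For large $d$, a general porcupine with body $\sigma$ and $d$ lines is joined to a porcupine with body $\sigma'$ by a chain of rational curves of stable maps, whose nodes are porcupines.
\end{lemma}

\begin{proof}
For large $m$, the variety of chains of $m$ links from $\sigma$ to $\sigma'$ is smooth and birationally rationally connected over $\bar k(B)$. By Lemma~\ref{Lem:Model} and weak approximation, it has a point whose links are small at every $b\in\Sigma$ and very general in the fixed fibres. All its vertices are then generic sections of $\X$. It suffices to treat one link, with distinct marked points.

Over $B\setminus\Sigma$ the line extends to a $\P^1$-bundle mapping to $\X$, because $L$ is relatively ample and a line cannot break. Extend this bundle over $\Sigma$ using the coordinates in which the link is small. We obtain a ruled surface with a map to $\X$ defined away from one point $\infty_b$ over each $b\in\Sigma$. The two marked sections $\sigma,\sigma'$ avoid these points.

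Let $D$ be a general sum of many fibres. Choose a general sum of fibres $D'$ with $\sigma+D\sim\sigma'+D'$. The general member of the pencil which they span is a section avoiding the points $\infty_b$. So the pencil joins two porcupines. Finally, the attached lines can be changed at will, since the lines through a point of $\X^\circ$ form a rationally connected variety.
\end{proof}

Fix a generic section $\sigma_0$. Let $S_e$ be the component of the space of stable maps containing the porcupines of degree $e$ with body $\sigma_0$. By Lemma~\ref{Lem:Stable}:
\begin{itemize}
\item[$(\dagger)$] any component containing generic sections becomes one of the $S_e$ after attaching enough lines.
\end{itemize}
Applying this to the finitely many Galois conjugates of the component of $\sigma_0$, we see that $S_e$ is defined over $k$ for large $e$.

Let $\overline S_e$ be a resolution of the closure of $S_e$ in the Kontsevich space of a projective closure of $\X$. We choose it to be an isomorphism over the unobstructed maps without automorphisms. Let $P(e,d)\subset\overline S_{e+d}$ be the closure of the irreducible locus of porcupines with $d$ lines and body in $S_e$.

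Two points of $\overline S_e$ are \emph{equivalent} if a chain of rational curves joins them. A very general fibre of the maximal rationally connected fibration $\overline S_e\dashrightarrow Q_e$ is a whole equivalence class \cite[IV.5]{K}. Call an irreducible closed subset \emph{absorbing} if it meets the very general fibre, so that it dominates $Q_e$. Call a set \emph{meagre} if it lies in a countable union of proper closed subsets. If $P$ is absorbing, and a non-meagre set of its points are equivalent to points of an irreducible closed set $P'$, then $P'$ is absorbing.

\subsection{Breaking a general section}

\begin{lemma}\label{Lem:Break}
There are integers $m>0$ and $e_1$ such that $P(e,m)$ is absorbing for all $e\ge e_1$.
\end{lemma}

\begin{proof}
Let $n$ be the degree of the twisting family, and let $h>0$ be the degree of its curves $\Gamma$. Embed $\X$ in $\P^N\times B$. The members of $M_n$ in the fibres are given by vectors of polynomials $F(w)=F_0+F_1w+\cdots$. Take their closure in the projective space of coefficients over $B$, and resolve it so that the coordinates of $F_0$ cut out a Cartier divisor $Z$. Then $F_0$ defines a morphism to the closure of $\X$. Let $\Y\to\X$ be its restriction over $\X$.

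If a family of curves in $\Y$ dominates a component of free curves in $\X$, then $\Y\to\X$ is smooth along its general member, by generic smoothness. So the twisting family gives vertical rational curves through a general point of $\Y$, disjoint from $Z$, along which $\Y\to\X$ is smooth and $T_{\Y/\X}$ is ample. We call them \emph{teeth}. By the Bogomolov--McQuillan theorem \cite[Theorem~1]{KST}, the general fibre of $\Y\to\X$ is rationally connected.

\smallskip
\emph{Step 1: for large $e$, attaching a general $\Gamma$ to a general section in $S_e$ gives a point of $S_{e+h}$.} For one fixed value $e'$, such combs lie in finitely many components. By $(\dagger)$, there is a $d$ such that attaching $d$ lines turns all of them into $S_{e'+h+d}$. For $e\ge e'+d$, specialise the section to a general porcupine with body in $S_{e'}$. The curve $\Gamma$ can be carried along, because over a dense open set the evaluation map of its family is a smooth surjection with irreducible fibres followed by a finite \'etale cover. The resulting comb is unobstructed and lies in $S_{e+h}$.

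\smallskip
\emph{Step 2: there is an integer $z_0$ with the following property. For every $A$ and all $e$ large in terms of $A$, a general $\sigma\in S_e$ lifts to a section $\zeta$ of the smooth locus of $\Y\to\X$ with}
$$\deg\zeta^*Z\le z_0,\qquad H^1(\zeta^*T_{\Y/\X}(-D))=0\ \text{ whenever }\deg D\le A.$$
By \cite{GHS} and weak approximation, a very general section in $S_e$ has a lift through a general point of $\Y$. Some irreducible family of such lifts dominates $S_e$, and its general member lies in the smooth locus of $\Y\to\X$. Choose such lifts for $h$ consecutive large values of $e$, and let $z_0$ bound their degrees on $Z$.

Attach many teeth and smooth a subcomb. By \cite[II.7.9 and II.7.10.1]{K}, the result is a free section satisfying the required vanishing. Its degree on $Z$ is unchanged. Further teeth can now be added one at a time, without obstruction. By Step~1, we reach $S_e$ for all large $e$. The vanishing of $H^1$ shows that the deformations of these lifts dominate $S_e$.

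\smallskip
\emph{Step 3: a pencil.} Put $a=z_0+|\Sigma|+2g+1$ and $A=a+z_0$, and take $\sigma,\zeta$ as in Step~2. Let $D=b_1+\dots+b_a$ be general. There is a rational function $\varphi$ on $B$ with polar divisor $D$ which vanishes along $\zeta^*Z+\Sigma$. We may deform $\zeta$, keeping $\sigma$ and the divisor $\zeta^*Z$ fixed, so that the parametrised curves $\gamma_j=\zeta(b_j)$ are general in the $M_{n,\sigma(b_j)}$.

Let $F(w)$ be the vector of polynomials given by $\zeta$, and consider the sections
$$\sigma_\tau=F(\tau\varphi),\qquad\tau\in\A^1.$$
They agree with $\sigma$ at $\Sigma$, so they are sections of $\X$. Since $\varphi$ vanishes along the zero divisor $\zeta^*Z$ of $F_0$, the map $B\times\A^1\dashrightarrow\X$ is regular along $\tau=0$ away from $D$. At $(b_j,0)$ it is resolved by one blow-up, whose exceptional curve maps by $\gamma_j$.

The limit at $\tau=0$ is thus the comb $\sigma\cup\gamma_1\cup\dots\cup\gamma_a$. It is a general point of a boundary stratum $H$ of codimension $a$. The normal vector of our curve at this point has $j$-th component equal to the principal part of $\varphi$ at $b_j$, tensored with $\partial_w$. As the parametrisations of the $\gamma_j$ are general, this is a general normal vector to $H$. On the blow-up of $H$, these rational curves therefore pass through a general point of the exceptional divisor without lying in it. So they sweep out a dense subset of the component containing $H$.

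Each $\gamma_j$ moves in the rationally connected family of curves through $\sigma(b_j)$. The closure of this family contains a contracted component carrying $n$ general lines. The resulting combs are unobstructed limits of porcupines, and have no automorphisms when the attaching points are general (the case $n=2$ with a single line through the point aside, where one first separates the two lines into a chain and then lets its vertices collide in $\overline S_{e+an}$). So the component is $S_{e+an}$, the stratum $H$ is absorbing, and its general point is equivalent to a point of $P(e,an)$. We take $m=an$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Curve}]
We first show, by induction, that $P(e,d)$ is absorbing for all $e\ge e_1$ and all positive multiples $d$ of $m$. By Lemma~\ref{Lem:Break}, a very general $\sigma\in S_{e+m}$ lies in the same smooth rationally connected fibre as a general porcupine of $P(e,m)$. So a rational curve joins them. Lines attached to $\sigma$ over $d$ general points of $B$ can be carried along this curve, by \cite{GHS} and condition (1) of Definition~\ref{Def:RSC}. Thus a non-meagre set of points of $P(e+m,d)$ are equivalent to points of $P(e,m+d)$. This is the inductive step.

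For any large $e'$, write $e'=e+d$ with $e_1\le e<e_1+m$ and $m\mid d$. Apply Lemma~\ref{Lem:Stable} to the pairs $(\sigma,\sigma_0)$, with $\sigma\in S_e$ very general. By countability, one threshold for $d$ works for a non-meagre set of $\sigma$. Only finitely many values of $e$ occur. So, for large $e'$, the closure $P_0\subset\overline S_{e'}$ of the porcupines with body $\sigma_0$ is absorbing.

Consider the Abel map $\overline S_{e'}\to\Pic^{e'}(B)$, $\sigma\mapsto\sigma^*L$. It sends a porcupine with body $\sigma_0$ and lines over a divisor $D$ to $\sigma_0^*L(D)$. Its restriction to $P_0$ is therefore dominant. The general fibre of this restriction is fibred over a linear system in rationally connected varieties, so it is rationally connected. Hence the dominant map $P_0\dashrightarrow Q_{e'}$ factors through $\Pic^{e'}(B)$. Since the Abel map factors through $Q_{e'}$, it is the maximal rationally connected fibration.

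Choose a large $e'$ such that $\Pic^{e'}(B)$ has a $k$-point, and choose $\overline S_{e'}$ over $k$. By the result on special fibres, $\overline S_{e'}$ has a $k$-point. The horizontal component of the corresponding stable map is a Galois-invariant section, that is, a point of $X(K)$.
\end{proof}

\section{Rational points over surfaces}\label{Sec:Points}

\subsection{The main theorem}

\begin{theorem}\label{Thm:Main}
Let $K$ be the function field of a complex surface, $X$ a smooth projective $K$-variety and $L$ an ample line bundle on $X$. If $(X,L)$ is geometrically rationally simply connected by chains, then $X(K)\ne\emptyset$.
\end{theorem}

\begin{proof}
By Theorem~\ref{Thm:Twist} there is a twisting family. It remains to arrange the local hypothesis of Theorem~\ref{Thm:Curve}. As in de Jong's proof of the period-index theorem \cite{dJ}, we do this on a cover which degenerates to a split one.

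Choose $s\in K\setminus\C$. Let $\Sigma$ be a finite set of places of $K/\C(s)$ outside which $(X,L)$ has good reduction. Let $P_1\in K[y]$ be monic and irreducible, such that $X$ has a pointed free line over $K[y]/(P_1)$. Let $P_0$ be monic of the same degree, with distinct roots in $K$. Let $u\in K^\times$ vanish to high order at $\Sigma$.

By Hensel's lemma, $uP_0+\varepsilon P_1$ has a root $y_0\in K[[\varepsilon]]$. Inside $\Omega=\bigcup_rK((\varepsilon^{1/r}))$, consider the algebraic closure $\kappa$ of $\C(\varepsilon)$ and the field $K'=K\kappa(y_0)$. Then $K'$ is the function field of a geometrically connected curve over a finite extension $k$ of $\kappa(s)$.

The pair $(X,L)$ has good reduction at the places of $K'/k$ which are not over $\Sigma$. At a place over $\Sigma$, the element $\varepsilon$ is a unit. So the root $y_0$ of $P_1+(u/\varepsilon)P_0$ is close to a root of $P_1$. By Krasner's lemma, the completion contains that root, and $X$ has a pointed free line over it.

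Theorem~\ref{Thm:Curve} gives a point of $X(K')$, hence of $X(K((\varepsilon^{1/r})))$ for some $r$. As $X$ is proper, this point specialises to a point of $X(K)$.
\end{proof}

\subsection{Examples and questions}

\begin{corollary}\label{Cor:Cases}
Let $K$, $X$ and $L$ be as in the first sentence of Theorem~\ref{Thm:Main}. Suppose that $(X,L)$ is geometrically birationally rationally simply connected by chains. Then $X(K)\neq\emptyset$ if either of the following holds geometrically:
\begin{enumerate}
\item every line is free;
\item the general fibre of $\ev$ on $\Ch_\ell$ is an open subset of a klt Fano variety, with complement of codimension at least two.
\end{enumerate}
\end{corollary}

\begin{proof}
In case (1), the general fibre is smooth, projective and rationally connected, so it contains a very free curve. In case (2), the smooth locus of the Fano variety contains a very free curve by \cite{Xu}, and a general deformation avoids any subset of codimension two.
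\end{proof}

Case (1) applies to $G/P$, for $P$ a maximal parabolic subgroup, whose birational rational simple connectedness is shown in \cite{dJHS}. Over $\C$, we thus recover their theorem on forms of $G/P$ without the explicit construction of very twisting surfaces.

\begin{remark}
For a general hypersurface of degree $d$ in $\P^N$, the vertices of a chain with fixed ends are cut out in $(\P^N)^{\ell-1}$ by equations of total degree $d^2$ in each factor. The expected canonical class is anti-ample exactly when $d^2\le N$. This is the range of the Tsen--Lang theorem, which is sharp.
\end{remark}

\begin{question}
Does Theorem~\ref{Thm:Main} hold under the birational condition alone? Does it hold for Fano varieties of Picard rank one which are strongly rationally simply connected in the sense of \cite{FGP}, with $L$ the ample generator?
\end{question}

\end{document}
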